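\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[utf8]{inputenc}
\def\Z{{\mathbb Z}}\def\T{{\mathbb T}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\cA{\mathcal A}\def\cH{\mathcal H}
\def\a{\alpha}\def\b{\beta}\def\d{\delta}\def\e{\varepsilon}\def\l{\lambda}
\def\w{\omega}\def\th{\theta}\def\ph{\varphi}\def\pa{\partial}
\def\<{\langle}\def\>{\rangle}
\def\tr{\operatorname{tr}}\def\id{\mathrm{id}}
\newtheorem{Main}{Theorem}\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{question}{Question}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}\newtheorem{defin}[theo]{Definition}
\theoremstyle{remark}\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Hénon maps tangent to the identity]{Small cycles and Herman rings for Hénon maps tangent to the identity}
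\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The second iterate of the Hénon map $H(x,y)=(y,x+y^2)$ is tangent to the identity at the origin of $\C^2$. Xavier Buff asked whether $H$ has small cycles, whether these can be of saddle and of elliptic type, whether $H$ has Herman rings, whether $0$ is a density point of their rotation numbers, and whether the same rotation numbers occur for the dissipative maps $(ay,x+y^2)$ with $a$ close to $1$. We answer the five questions positively. Our result on the Herman rings of $H$ holds for every area preserving holomorphic germ with an isolated unipotent fixed point. The proofs build on Krikorian's idea of obtaining Herman rings from complex periodic orbits of a limit vector field, and they need no computer.
\end{abstract}
\maketitle
\tableofcontents

\section{Germs tangent to the identity, Herman rings and Buff's questions}

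\subsection{Germs tangent to the identity}
In one complex variable, the Leau--Fatou flower theorem leaves no room for recurrence near a parabolic fixed point. In two variables much is known about the orbits that converge to such a point (see \cite{Ha}, \cite{Ab}), and much less about those that stay close to it without converging. One says that a map has \emph{small cycles} at a fixed point if every punctured neighborhood of the point contains a whole periodic orbit.

\subsection{Herman rings}
Let $\T=\R/\Z$ and $\T_s=\{|\Im\th|<s\}/\Z$.

\begin{defin}
A \emph{Herman ring} of a holomorphic map $f$, with period $n$ and irrational rotation number $\a$, is a holomorphic embedding $\ph:\T_s\to\C^2$ such that $f^n\circ\ph(\th)=\ph(\th+\a)$. It is \emph{genuine} if $\ph$ extends holomorphically to the unit disk neither as a function of $e^{2\pi i\th}$ nor as a function of $e^{-2\pi i\th}$. It is \emph{attracting} if $\ph(\T_s)$ attracts a neighborhood of $\ph(\T)$ under $f^n$.
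\end{defin}

As in \cite{Bu}, the period is not required to be minimal. A genuine ring is not a piece of a Siegel disk.

Whether a dissipative Hénon map can have a genuine Herman ring was left open by Bedford and Smillie \cite{BS}. For perturbations of one-dimensional maps that already have a ring, see \cite{Ya} and the related work \cite{GY}. The problem was solved by Krikorian \cite{Kr}. He shows that, near a resonance, a rescaled Hénon map is close to the flow of a polynomial vector field. With the help of a computer he finds a complex periodic orbit of this field, and he turns it into a Herman ring by adjusting parameters in a KAM scheme. For K3 surfaces see \cite{Cao}.

\subsection{Buff's questions}
Consider
$$H_a(x,y)=(ay,x+y^2),\qquad H=H_1 .$$
The map $H^2$ has Jacobian $1$ and
$$H^2(x,y)=(x,y)+(y^2,x^2)+O^3(x,y).$$
Buff \cite{Bu} observed that the second iterate of the cubic map $(y,x+y^3)$ preserves real planes on which classical KAM theory produces invariant circles, and hence Herman rings. This argument is not available for $H$, because no invariant real plane cuts the levels of $x^3-y^3$ in circles. He asked the following.

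\begin{question}\label{q1} Are there small cycles of $H$ at the origin?\end{question}
\begin{question}\label{q2} Are there small cycles of saddle type, and also of elliptic type?\end{question}
\begin{question}\label{q3} Is there a Herman ring for $H$?\end{question}
\begin{question}\label{q4} Does the set $\Theta$ of rotation numbers of Herman rings of $H$ have positive measure, and is $0$ a density point of it?\end{question}
\begin{question}\label{q5} If $\vartheta\in\Theta$ is of bounded type, are there parameters $a$ arbitrarily close to $1$, with $|a|<1$, for which $H_a$ has a Herman ring of rotation number $\vartheta$?\end{question}

He expected positive answers to the first four and made no prediction for the fifth. To our knowledge they have remained open. A remark in \cite{Kr} indicates that its method also produces rings for some maps close to $H$ in the full two-parameter Hénon family. This concerns neither $H$ itself, for which there is no parameter to adjust, nor the prescribed curve $(H_a)$.

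\section{Results}
For $\gamma,\kappa>0$ let
$$DC(\gamma,\kappa)=\{\a\in(0,1)\mid \forall k\ge1,\ \operatorname{dist}(k\a,\Z)\ge\gamma\a k^{-\kappa}\}.$$
The \emph{action} of a loop $Z:\T\to\C^2$ is $\cA(Z)=\oint_Z y\,dx$.

\subsection{Existence of Herman rings in the area preserving case}

\begin{Main}[Herman rings at unipotent fixed points]\label{main:A}
Let $G$ be a holomorphic germ of $(\C^2,0)$ with $\det DG\equiv1$. Assume that both eigenvalues of $DG(0)$ equal $1$ and that $0$ is an isolated fixed point. Fix $\gamma,\kappa$ and a neighborhood of $0$. Every small enough $\a\in DC(\gamma,\kappa)$ is the rotation number of a genuine Herman ring of $G$, of period $1$ and nonzero action, contained in this neighborhood.
\end{Main}

There is no genericity assumption and no real structure. Since the fixed points of any iterate of a Hénon map are isolated \cite{FM}, Herman rings accumulate on every periodic point of a Hénon map whose two multipliers are roots of unity. Taking $G=H^2$ and using Lemma \ref{lem:dc} below, we answer Questions \ref{q3} and \ref{q4}.

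\begin{cor}
The set $\Theta$ contains every Diophantine number. The rotation numbers of the rings of period $2$ already have density $1$ at $0$.
\end{cor}

\subsection{Existence of small cycles}
The next theorem answers Questions \ref{q1} and \ref{q2}.

\begin{Main}[Small saddle and elliptic cycles]\label{main:B}
For every large $q\equiv3\pmod 6$, the map $H$ has a saddle cycle and an elliptic cycle, of periods dividing $2q$, contained in $\{0<\|(x,y)\|<C/q\}$. For both of them $\tr DH^{2q}$ is real and
$$|\tr DH^{2q}-2|\asymp q^4e^{-\pi q/(2\sqrt3)} .$$
\end{Main}

\subsection{Existence of Herman rings in the dissipative case}

\begin{Main}[Attracting Herman rings for $H_a$]\label{main:C}
Fix $\gamma,\kappa$. For every small enough $\a\in DC(\gamma,\kappa)$ there are a parameter $a$ with $|a|<1$, $|1-a|\asymp\a^2$, and an integer $q\asymp\ln(1/\a)$, such that $H_a$ has a genuine attracting Herman ring of period $2q$ and rotation number $\a$.
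\end{Main}

Let $\vartheta\in(0,1)$ be any Diophantine number, and apply the theorem to $\a=\vartheta/m$ with $m\to\infty$. Then $a\to1$, and $H_a^{2qm}$ rotates the ring by $\vartheta$. This answers Question \ref{q5}.

\begin{rem}
This answer uses the freedom in the period that Buff's definition allows. We do not know whether the period can be kept bounded. The rings of Theorem \ref{main:A} cannot serve for that purpose: their action is nonzero, so by Lemma \ref{lem:action} they are not limits of rings of dissipative maps.
\end{rem}

\section{Sketch of the proof}

\subsection{From periodic orbits to Herman rings}
Following \cite{Kr}, we rescale so that the map becomes $\id+\a(X+o(1))$, find a complex periodic orbit of $X$, and use one parameter to fix the frequency. Our fields $X$ are Hamiltonian, so their periodic orbits are never isolated. We select one by prescribing its action (Section \ref{sec:kam}). In Theorem \ref{main:A} the parameter is the complex rescaling factor itself, and the periodic orbit is a closed geodesic of a translation surface (Section \ref{sec:A}).

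\subsection{The resonances $1/q$}
At a rational frequency a family of periodic orbits is expected to break up, but only by an exponentially small amount. Theorem \ref{main:B} needs a lower bound for this amount. We solve the invariance equation for the Fourier modes $|k|\le 3q/5$, within a class having a symmetry of order three like the one used in \cite{Kr}. The coefficients of positive index turn out to be positive, and this prevents cancellation in the resonant term (Sections \ref{sec:annulus} and \ref{sec:fourier}). Positivity is used in a similar spirit, in the Borel plane, by Gelfreich and Sauzin \cite{GS}.

\subsection{A second vector field}
Near the resonance, the return map $H_a^{2q}$ is itself close to a flow. It is the flow of a pendulum with a torque proportional to $1-a$ (Section \ref{sec:return}). The two equilibria give Theorem \ref{main:B}. When the torque makes them collide, the pendulum degenerates to the Weierstrass equation. This equation has a periodic orbit of zero action, which gives Theorem \ref{main:C}.

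\section{Notations and preliminaries}
We write $j=e^{2\pi i/3}$, and $\<f\>$ for the mean of $f$ on $\T$. The letters $C$ and $c$ denote positive constants that may change from line to line.

\begin{lemma}\label{lem:dc}
The set $(0,\a_0)\smallsetminus DC(1,2)$ has measure $O(\a_0^3)$. If $\vartheta\in(0,1)$ is Diophantine, one set $DC(\gamma,\kappa)$ contains all the numbers $\vartheta/m$, $m\ge1$.
\end{lemma}
\begin{proof}
Let $\a<\a_0<1/2$ and $|k\a-l|<\a k^{-2}$. Then $l\ge1$, so $k>1/(2\a_0)$ and $l\le2k\a_0$. For given $k,l$ such $\a$ lie in an interval of length $2\a_0k^{-3}$, and we sum these lengths. The second claim follows from $\operatorname{dist}(k\vartheta/m,\Z)\ge\operatorname{dist}(k\vartheta,\Z)/m$.
\end{proof}

Changing $\th$ into $-\th$ changes the sign of a rotation number, so it is enough to consider positive ones.

The action is quadratic:
\begin{equation}\label{eq:quad}
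\cA(Z+W)=\cA(Z)+\<\det(Z',W)\>+\cA(W).
\end{equation}

\begin{lemma}\label{lem:action}
If $F$ is holomorphic on a convex domain and has constant Jacobian $\l$, then $\cA(F\circ Z)=\l\cA(Z)$. In particular a Herman ring of a dissipative Hénon map has zero action. A ring with nonzero action is genuine.
\end{lemma}
\begin{proof}
The form $F^*(y\,dx)-\l y\,dx$ is closed, hence exact. The last claim is Cauchy's theorem.
\end{proof}

\section{A KAM theorem for maps close to the identity}\label{sec:kam}
Let $\mathcal B\subset\C^2$ be a bidisk and $\mathcal D\subset\C$ a disk centered at $\mu_0$. Let $(X_\mu)_{\mu\in\mathcal D}$ be a bounded holomorphic family of divergence free vector fields on $\mathcal B$. We assume that there is a holomorphic family of embeddings $Z_\mu:\T_s\to\mathcal B$ with
\begin{equation}\label{eq:orbits}
\Omega(\mu)Z_\mu'=X_\mu\circ Z_\mu,\qquad\Omega(\mu_0)=1,\qquad\Omega'(\mu_0)\ne0,\qquad\cA(Z_\mu)\equiv A .
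\end{equation}

\begin{theo}\label{th:kam}
Let $\a_n\to0$ in $DC(\gamma,\kappa)$. Let $F_{n,\mu}=\id+\a_nX_{n,\mu}$, where the holomorphic families $X_{n,\mu}$ converge to $X_\mu$ uniformly on $\mathcal B\times\mathcal D$. Assume that $F_{n,\mu}$ has constant Jacobian $\l_n(\mu)$, and that
\begin{enumerate}
\item either $\l_n\equiv1$,
\item or $A=0$ and $|1-\l_n|\le2(1-|\l_n|)$ on $\mathcal D$.
\end{enumerate}
Then for large $n$ there is $\mu_n$ such that $F_{n,\mu_n}$ has a Herman ring $\ph_n$ of period $1$ and rotation number $\a_n$. Moreover $\mu_n\to\mu_0$, and $\ph_n\to Z_{\mu_0}$ on a fixed strip.
\end{theo}

This is a complex relative of Moser's small twist theorem \cite{Mo}. The proof uses the moving frame of \cite{LGJV}, \cite{CCL}. We give it because we need estimates that are uniform as $\a_n\to0$ and $\l_n\to1$.

\begin{proof}
Put $Z_*=Z_{\mu_0}$. Since $Z_*'$ does not vanish, there is a real analytic $N_*:\T\to\C^2$ with $\det(Z_*',N_*)=1$. We decrease $s$ so that $Z_*$ and $N_*$ are holomorphic near the closure of $\T_s$ and $Z_*(\T_s)\Subset\mathcal B$. We drop the index $n$ from $F$, $\a$, $\l$, and write $f_+=f(\cdot+\a)$. Since $X_\mu$ is divergence free, $(\l-1)/\a$ tends to $0$ near $\mu_0$, together with its $\mu$-derivative.

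Let $L_\l f=(f_+-\l f)/\a$. In both cases $|e^{2\pi ik\a}-1|\le3|e^{2\pi ik\a}-\l|$. So on functions of zero mean the Fourier multipliers of $L_1^{-1}$ and $L_\l^{-1}$ are at most $C|k|^\kappa$. They tend to $1/(2\pi ik)$ as $n\to\infty$.

Consider a pair $(Z,\mu)$ with $Z$ holomorphic on $\T_{s'}$, $s/2<s'\le s$. Assume that $Z-Z_*$, its first two derivatives and $\mu-\mu_0$ are bounded by a small constant $\d_0$. Set
$$e=(F_\mu\circ Z-Z_+)/\a,\qquad\e=\sup_{\T_{s'}}\|e\|+|\cA(Z)-A| .$$
In Steps 1 to 4, $O(\e^k)$ denotes a term bounded on $\T_{s'-\d}$ by $C\d^{-C}\e^k$, with $C$ independent of $n$, $\d$ and the pair.

\smallskip\noindent\emph{Step 1: the frame.}
Let $N=N_*/\det(Z',N_*)$ and let $M$ be the matrix with columns $Z',N$, so that $\det M=1$. The function $S=\det(DF_\mu(Z)N,N_+)/\a$ is bounded, because $DF_\mu-I$ and $N_+-N$ are at most $C\a$. We have $DF_\mu(Z)Z'=Z_+'+\a e'$ and $\det DF_\mu=\l$. Hence
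$$M_+^{-1}DF_\mu(Z)M=\begin{pmatrix}1&\a S\\0&\l\end{pmatrix}+\a\,O(\e).$$
Write $(e_1,e_2)=M_+^{-1}e$ and $(v_1,v_2)=M_+^{-1}\pa_\mu X_{n,\mu}(Z)$. Replace $(Z,\mu)$ by $(Z+\chi_1Z'+\chi_2N,\mu+m)$, where $\chi_1,\chi_2,m$ are $O(\e)$. The second derivatives of $F$ are at most $C\a$. So, up to $O(\e^2)$, the new error has the following components in the frame $M_+$:
\begin{equation}\label{eq:newerr}
e_1+S\chi_2+mv_1-L_1\chi_1,\qquad e_2+mv_2-L_\l\chi_2 .
\end{equation}

\smallskip\noindent\emph{Step 2: two means.}
Lemma \ref{lem:action} gives $\cA(F_\mu\circ Z)=\l\cA(Z)$. We expand the left side by \eqref{eq:quad}, and we also differentiate the identity in $\mu$. This gives
\begin{equation}\label{eq:means}
\<e_2\>=\frac{\l-1}\a\cA(Z)+O(\e^2),\qquad\<v_2\>=\frac{\pa_\mu\l}\a\cA(Z)+O(\e)=O(\e).
\end{equation}
The last equality holds because either $\l\equiv1$ or $|\cA(Z)|\le\e$.

\smallskip\noindent\emph{Step 3: nondegeneracy.}
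Let $E=\<v_1+SL_\l^{-1}(v_2-\<v_2\>)\>$. As $n\to\infty$ and $\d_0\to0$, the functions $v_1,v_2,S$ converge on $\T_{s/4}$ to limits $v_1^*,v_2^*$ and $S^*=\det(DX_{\mu_0}(Z_*)N_*-N_*',N_*)$. Write $\pa_\mu Z_\mu=\psi_1Z_*'+\psi_2N_*$ at $\mu_0$. Differentiating \eqref{eq:orbits}, we get
$$\Omega'(\mu_0)=v_1^*+S^*\psi_2-\psi_1',\qquad\psi_2'=v_2^*,\qquad\<\psi_2\>=0.$$
So $E\to\<v_1^*+S^*\psi_2\>=\Omega'(\mu_0)$. We fix $\d_0$ such that $|E|\ge|\Omega'(\mu_0)|/2$ for large $n$.

\smallskip\noindent\emph{Step 4: the correction.}
Take
$$\chi_2=A-\cA(Z)+L_\l^{-1}(e_2-\<e_2\>)+mL_\l^{-1}(v_2-\<v_2\>).$$
By Step 3 there is $m=O(\e)$ for which $e_1+S\chi_2+mv_1$ has zero mean. Let $\chi_1$ be the image of this function by $L_1^{-1}$. The first component of \eqref{eq:newerr} then vanishes. By \eqref{eq:means} the second one equals
$$\<e_2\>+m\<v_2\>+\frac{\l-1}\a(A-\cA(Z))=\frac{\l-1}\a A+O(\e^2),$$
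and $(\l-1)A=0$. By \eqref{eq:quad} the new action is $A+O(\e^2)$. So the new value of $\e$ is $O(\e^2)$.

\smallskip\noindent\emph{Step 5: iteration.}
For the initial pair $(Z_*,\mu_0)$ the error $\e_0$ tends to $0$ as $n\to\infty$. We iterate with losses of width $s2^{-k-2}$, $k\ge0$, and obtain $\e_{k+1}\le C^{k+1}\e_k^2$. Thus $\e_k\le(C'\e_0)^{2^k}$. The sum of the corrections tends to $0$ with $\e_0$ in the $C^2$ norm, so the bound $\d_0$ is never reached. The limit pair solves $F_\mu\circ Z=Z_+$ on $\T_{s/2}$. Being close to $Z_*$, the map $Z$ is an embedding on $\T_{s/4}$.
\end{proof}

\section{Existence of Herman rings in the area preserving case (Theorem \ref{main:A})}\label{sec:A}

\subsection{The limit vector field}
The germ $G$ acts unipotently on each space of jets. Therefore $G=\exp X$ for a formal vector field $X$ with nilpotent linear part. The jets of $\exp(tX)$ are polynomial in $t$ and preserve area for $t\in\Z$. Hence
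$$X=X_\cH:=\cH_y\pa_x-\cH_x\pa_y$$
for a formal series $\cH=O^2(x,y)$ whose quadratic part is degenerate. The components of $G-\id$ are obtained from those of $X$ by an invertible matrix of formal series. As the fixed point is isolated, $(\cH_x,\cH_y)\supset(x,y)^{n_0}$ for some $n_0$.

The next lemma is a complex version of the adapted coordinates of Varchenko \cite{Va}.

\begin{lemma}\label{lem:adapted}
After an area preserving polynomial change of coordinates, there are coprime positive weights $w_1,w_2$ for $x,y$ and a number $d>1$ such that the part of $\cH$ of lowest weight has weight $(w_1+w_2)d$ and is of the form
\begin{equation}\label{eq:P}
P=c_0\,x^ky^l\prod_\nu(y^{w_1}-\zeta_\nu x^{w_2})^{m_\nu},\qquad k,\ l,\ m_\nu\le d,
\end{equation}
with distinct $\zeta_\nu\ne0$.
\end{lemma}
\begin{proof}
In given coordinates, let $\Gamma$ be the Newton polygon of $\cH$, and let $(d,d)$ be the point where the diagonal enters $\Gamma$. If the quadratic part is a multiple of $y^2$, the weights $(2,3)$ show that $d\ge6/5$. We only consider coordinates in which $d\ge6/5$.

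Restricting the inclusion $(\cH_x,\cH_y)\supset(x,y)^{n_0}$ to the axes, we see that $\Gamma$ contains $(n_0+1,1)$ and $(1,n_0+1)$. So $d\le n_0+1$. Also, any supporting line at $(d,d)$, with normal $(w_1,w_2)$, satisfies $w_2\le5(n_0+1)w_1$ and $w_1\le5(n_0+1)w_2$. Thus $(d,d)$ lies on a compact face whose lattice endpoints belong to a fixed bounded set. Hence $d$ takes finitely many values, and we choose coordinates that maximize it.

If $(d,d)$ is a vertex, suitable weights give $P=c_0(xy)^d$. Otherwise we take the weights of the edge through $(d,d)$. Then $P$ factors as in \eqref{eq:P}, with $k,l<d$. Suppose that $m_\nu>d$. From $(w_1+w_2)d\ge m_\nu w_1w_2$ we deduce that one weight, say $w_1$, equals $1$. Take $y-\zeta_\nu x^{w_2}$ as the new coordinate $y$. The lowest weight does not change, and $P$ becomes divisible by $y^{m_\nu}$. So $(d,d)$ is outside the new polygon, which contradicts maximality.
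\end{proof}

\subsection{The periodic orbit}
We use a theorem of Masur \cite{Ma}: for a nonzero holomorphic $1$-form on a compact Riemann surface, the associated flat metric has a cylinder of closed geodesics that avoid the zeros. (In genus one this is obvious.)

\begin{lemma}\label{lem:orbit}
There are $T\in\C^*$ and an embedded loop $Z_*:\T\to\{P=1\}$ with $Z_*'=TX_P(Z_*)$. Its action is $dT$.
\end{lemma}
\begin{proof}
By Euler's identity, the form
$$\varpi=\frac{w_2\,y\,dx-w_1\,x\,dy}{(w_1+w_2)d}$$
takes the value $1$ on $X_P$ along the smooth curve $\{P=1\}$. So it is the time form of $X_P$, and this gives the value of the action.

Let $u=y^{w_1}/x^{w_2}$. Then $\varpi$ is a constant multiple of $xy\,du/u$. On the curve, \eqref{eq:P} gives
$$|xy|^{-d}=|c_0|\,|u|^{(l-d)/w_1}\prod_\nu|u-\zeta_\nu|^{m_\nu}.$$
The exponents on the right add up to $(d-k)/w_2\ge0$. So $xy$ is bounded as $u\to0$ or $u\to\infty$, and it is $O(|u-\zeta_\nu|^{-1})$ as $u\to\zeta_\nu$. It follows that $\varpi$ has at most simple poles on the smooth compactification of a component of the curve.

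Near a simple pole, $\varpi$ is a multiple of $d\zeta/\zeta$ in a suitable coordinate, and a small circle is the required loop. If there is no pole, we apply Masur's theorem and choose in the cylinder a closed geodesic that misses the finitely many points at infinity.
\end{proof}

\subsection{Conclusion}
Let $\Lambda_\d(x,y)=(\d^{w_1}x,\d^{w_2}y)$ and $m=(w_1+w_2)(d-1)$, a positive integer. The map $\Lambda_\d^{-1}G\Lambda_\d$ is holomorphic for small $\d\ne0$, and the formal identity $G=\exp X_\cH$ gives its expansion in $\d$:
$$\Lambda_\d^{-1}\circ G\circ\Lambda_\d=\id+\d^m(X_P+O(\d)),$$
uniformly on any bidisk. For $\mu$ close to $1$ choose $\d=(\a T\mu)^{1/m}$. We obtain area preserving maps $\id+\a(\mu TX_P+O(\a^{1/m}))$. Condition \eqref{eq:orbits} holds with $Z_\mu=Z_*$ and $\Omega(\mu)=\mu$.

Case (1) of Theorem \ref{th:kam} applies to every sequence $\a_n\to0$ in $DC(\gamma,\kappa)$. So for all small $\a$ in this set it gives a ring close to $Z_*$. The image of this ring by $\Lambda_\d$ is a small ring of $G$. Its action is nonzero by Lemma \ref{lem:orbit}, and it is genuine by Lemma \ref{lem:action}. \qed

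\section{An almost invariant annulus at the resonance $1/q$}\label{sec:annulus}
From now on $G_a=H_a^2$ and $G=G_1$, so that
$$G_a(x,y)=\bigl(a(x+y^2),\ ay+(x+y^2)^2\bigr).$$
We set $\rho=e^{-\pi/(2\sqrt3)}$.

\subsection{A symmetric periodic orbit}
To a sequence $\mathbf c=(c_k)$, indexed by the integers prime to $3$, we associate
$$U(z)=\sum_{k\equiv1\,(3)}c_kz^k,\qquad V(z)=\sum_{k\equiv2\,(3)}c_kz^k,\qquad Q(\mathbf c)_k=\sum_{l+m=k,\ l\equiv m\,(3)}c_lc_m .$$
The system
\begin{equation}\label{eq:dixon}
zU'=V^2,\qquad zV'=U^2
\end{equation}
is then equivalent to $kc_k=Q(\mathbf c)_k$. Its solutions are Dixon's elliptic functions \cite{Di}. We call $\mathbf c$ \emph{symmetric} if $c_{-k}=(-1)^{k+1}c_k$.

\begin{lemma}\label{lem:dixon}
The symmetric sequence
$$c_k^0=\frac{3\rho^k}{1-(-\rho^2)^k}$$
defines a solution $(U^0,V^0)$ of \eqref{eq:dixon} on $\rho<|z|<1/\rho$. The constant $\Phi=(U^0)^3-(V^0)^3$ is real and nonzero. On this annulus, the system linearized along $(U^0,V^0)$ has no nonzero holomorphic solution with a symmetric sequence of coefficients.
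\end{lemma}
\begin{proof}
Consider $\dot U=V^2$, $\dot V=U^2$ on a cubic $U^3-V^3=\Phi\ne0$. The time form $dU/V^2$ is the holomorphic $1$-form of this elliptic curve. So $U,V$ are elliptic functions of the time $t$, with a period lattice $\Lambda$. They have three simple poles, with residues $-(j^k,j^{2k})$, $k=0,1,2$. We put the first pole at $t=0$.

The map $(U,V)\mapsto(jU,j^2V)$ preserves the time form and permutes the poles cyclically. It is thus a translation of order $3$, and the poles form a lattice $\Lambda'$ in which $\Lambda$ has index $3$. The map $(U,V)\mapsto(jU,jV)$ fixes the poles and multiplies the time form by $j^{-1}$. So both lattices are invariant under multiplication by $j$, and $\Lambda=(1-j)\Lambda'$. By homogeneity we may choose $\Phi$ so that $\Lambda'=\frac{2\pi i}3\Z[j]$. Exchanging $U$ and $V$ if needed, the translation by $2\pi i/3$ acts as $(U,V)\mapsto(jU,j^2V)$.

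Put $\rho z=e^t$. Since $\frac{2\pi i}3(1-j)=i\pi+\pi/\sqrt3$, the functions $U,V$ are invariant under $z\mapsto-z/\rho^2$. Their poles lie on the circles $|z|\in\rho^{2\Z+1}$. Let $c_k$ be their Laurent coefficients on $|z|=1$. The residue theorem on $1\le|z|\le\rho^{-2}$ gives $(-\rho^2)^kc_k-c_k=-3\rho^k$. So $c_k=c_k^0$, and $\Phi$ is real because these numbers are.

The linearized system has the independent solutions $(\dot U,\dot V)$ and $(U,V)+t(\dot U,\dot V)$. Only the multiples of the first are single valued in $z$, and its coefficients $kc_k^0$ do not form a symmetric sequence.
\end{proof}

\subsection{The truncated equation}
Let $q\equiv3\pmod6$ be large and put
$$\w=2\pi/q,\qquad K=\lfloor3q/5\rfloor,\qquad s_k=\frac q\pi\sin\frac{\pi k}q,\qquad\eta=\rho^{3q/5}.$$
The following proposition is proved in Section \ref{sec:fourier}.

\begin{prop}[Positivity]\label{prop:fourier}
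There is a real symmetric sequence $\mathbf c$, with $c_k=0$ for $|k|>K$, such that for $|k|\le K$
$$s_kc_k=Q(\mathbf c)_k,\qquad C^{-1}\le c_k/c_k^0\le C .$$
The constant $C$ does not depend on $q$, and $c_k\to c_k^0$ for each $k$ as $q\to\infty$.
\end{prop}

The corresponding $U,V$ converge to $U^0,V^0$ locally uniformly on $\rho<|z|<1/\rho$. Define the $q$-periodic functions
$$u(t)=i\w U(e^{i\w t}),\qquad v(t)=i\w V(e^{i\w t}),\qquad Z(t)=\bigl(u(t-\tfrac12),v(t)\bigr).$$
We write $O^*(x)$ for a term bounded by $q^Cx$. Unless otherwise stated, estimates are uniform on any fixed strip $|\Im t|\le R$. By Cauchy's inequalities they then hold for the $t$-derivatives too.

\begin{lemma}\label{lem:kick}
The error $E(t)=G(Z(t))-Z(t+1)$ is $O^*(\eta)$. The function $b(t)=\det(Z'(t+1),E(t))$ satisfies
$$\sum_{n=0}^{q-1}b(t+n)=\mathsf D\sin2\pi t+O^*(\eta^2),\qquad\text{where}\quad\mathsf D\in i\R,\quad|\mathsf D|\asymp\rho^q .$$
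\end{lemma}
\begin{proof}
Let
$$r_1(t)=v(t)^2-u(t+\tfrac12)+u(t-\tfrac12),\qquad r_2(t)=u(t)^2-v(t+\tfrac12)+v(t-\tfrac12).$$
By Proposition \ref{prop:fourier}, $r_1$ and $r_2$ are the parts of $v^2$ and $u^2$ made of the modes $e^{ik\w t}$ with $K<|k|\le2K$. They are therefore $O^*(\eta)$. We have
$$E(t)=\bigl(r_1(t),\ r_2(t+\tfrac12)+2u(t+\tfrac12)r_1(t)+r_1(t)^2\bigr).$$
Since $2(uu')(t+\frac12)-v'(t+1)=-v'(t)+O^*(\eta)$, it follows that
$$b(t)=(u'r_2)(t+\tfrac12)-(v'r_1)(t)+O^*(\eta^2).$$
The products $u'r_2$ and $v'r_1$ only contain modes with $0<|k|\le3K<2q$. Summing over $n$ thus keeps the modes $\pm q$, and the shift by $\frac12$ multiplies these by $-1$. The coefficient of the mode $q$ in $u'r_2+v'r_1$ is $\w^4\Sigma$, where
$$\Sigma=\sum k\,c_kc_lc_m\qquad(k+l+m=q,\quad k\equiv l\equiv m\ (3),\quad|l+m|>K).$$
By symmetry, the coefficient of the mode $-q$ is $(-1)^q\w^4\Sigma=-\w^4\Sigma$. This gives the formula, with $\mathsf D=-2iq\w^4\Sigma$.

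It remains to see that $\Sigma\asymp q^3\rho^q$. The $O(q^2)$ terms with $k,l,m>0$ are positive and at most $Cq\rho^q$. Those with $k,l\in[q/5,3q/10]$ are at least $cq\rho^q$, and there are at least $cq^2$ of them. Any other term has exactly one negative index $-n$ and is $O(q\rho^{q+2n})$. There are $O(q)$ such terms for each $n$, so together they are $O(q^2\rho^q)$.
\end{proof}

\section{The first return map and the pendulum}\label{sec:return}

\subsection{Coordinates}
On the wide strip $|\Im t|\le q/10$, the point $e^{i\w t}$ stays in a compact part of $\rho<|z|<1/\rho$. There,
$$\Delta(t):=\det(Z'(t),Z(t))=(1+o(1))\Delta_0,\qquad\Delta_0=i\w^3\Phi .$$
Let $N=Z/\Delta$ and
$$\Psi(t,r)=(1+2r/\Delta(t))^{1/2}Z(t).$$
This map has Jacobian $1$, and $\pa_r\Psi(t,0)=N(t)$. In the variables $(\w t,r/\w^3)$, the map $\Psi/\w$ converges to a local biholomorphism. So $\Psi$ has an inverse branch on the ball of center $Z(t)$ and radius $c/q$, which sends $Z(t)$ to $(t,0)$. The derivatives of $\Psi$ and of these branches, of any given order, are $O^*(1)$.

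\subsection{The rescaled return map}
\begin{prop}\label{prop:pendulum}
Let $\varsigma$ be the sign of $\Phi$. There are complex numbers $\mathsf T,h,\e_q$ with
$$|\mathsf T|\asymp q^4,\qquad|h|\asymp q^2\rho^{q/2},\qquad|\e_q|\asymp q^2\rho^q,\qquad\e_q/|\e_q|\to\varsigma,$$
for which the following holds. Let $\widetilde\Psi(t,p)=\Psi(t,hp/\mathsf T)$ and $a=1-\mu\e_q$. Uniformly for $(t,p,\mu)$ in a bounded subset of $\C^3$, and for $q$ large, $\widetilde\Psi$ is injective and $G_a^q\circ\widetilde\Psi=\widetilde\Psi\circ F_\mu$, where
\begin{equation}\label{eq:pendulum}
F_\mu(t,p)=(t,p)+h\Bigl((p,\ \sin2\pi t+\mu)+O(e^{-cq})\Bigr).
\end{equation}
The map $F_\mu$ is holomorphic in $(t,p,\mu)$ and has constant Jacobian $a^{2q}$.
\end{prop}
\begin{proof}
Put $\e=1-a$. For $|r|,|\e|\le q^{-C}$, the map $G_a$ lifts by $\Psi$ to
$$(t,r)\mapsto\bigl(t+1+f(t,r,\e),\ r+g(t,r,\e)\bigr),$$
where the derivatives of $f$ and $g$ are $O^*(1)$. Define
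$$S(t)=\det\bigl(DG(Z(t))N(t),N(t+1)\bigr),\qquad b_1(t)=\det\bigl(Z'(t+1),\pa_\e G_{1-\e}(Z(t))\bigr).$$
At $r=\e=0$ we have
$$f=O^*(\eta),\quad g=b+O^*(\eta^2),\quad f_r=S+O^*(\eta),\quad g_\e=b_1+O^*(\eta).$$
For $\e=0$, area preservation reads $(1+f_t)(1+g_r)-f_rg_t=1$. This identity and its $r$-derivative give, at $r=0$,
$$g_r=O^*(\eta),\qquad g_{rr}=-S'+O^*(\eta).$$
Therefore, when $r=O(\rho^{q/2})$ and $\e=O^*(\rho^q)$,
\begin{equation}\label{eq:fg}
f=S(t)r+O^*(\eta),\qquad g=b(t)+\e b_1(t)-\tfrac12S'(t)r^2+O^*(\eta\rho^{q/2}).
\end{equation}

The functions $S$ and $b_1$ are $q$-periodic and $O^*(1)$ on the wide strip. Their Fourier coefficients of index $kq$ are thus $O^*(e^{-\pi|k|q/5})$. With $\mathsf T=\int_0^qS$ and $\mathsf B=\int_0^qb_1$, we obtain, up to $O(e^{-cq})$,
\begin{equation}\label{eq:avg}
\sum_{n=0}^{q-1}S(t+n)=\mathsf T,\qquad\sum_{n=0}^{q-1}S'(t+n)=0,\qquad\sum_{n=0}^{q-1}b_1(t+n)=\mathsf B .
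\end{equation}
Let $X(x,y)=(y^2,x^2)$. Up to $O(q^{-3})$ we have $DG(Z)Z=Z+2X(Z)$ and $Z(t+1)=Z+X(Z)$. Also $\det(X(Z),Z)=(1+o(1))\Delta_0$ and $\pa_\e G_{1-\e}(Z)=-Z+O(q^{-2})$. Hence
$$\mathsf T=(1+o(1))\,q/\Delta_0,\qquad\mathsf B=-(1+o(1))\,q\Delta_0 .$$

By \eqref{eq:fg} and induction, the iterates of $(t,r)$ satisfy $r_n=r+O^*(\eta)$ and $t_n=t+n+O^*(\rho^{q/2})$ for $n\le q$. Replacing $(t_n,r_n)$ by $(t+n,r)$ in \eqref{eq:fg} only changes the error terms by quantities of the same size, since $b'=O^*(\eta)$. We now sum over $n$, using Lemma \ref{lem:kick} and \eqref{eq:avg}:
$$t_q-q=t+\mathsf Tr+O(e^{-cq}\rho^{q/2}),\qquad r_q=r+\mathsf D\sin2\pi t+\mathsf B\e+O(e^{-cq}\rho^q).$$
Choose $h$ with $h^2=\mathsf{TD}$, and let $\e_q=\mathsf D/\mathsf B$. Substituting $r=hp/\mathsf T$ and $\e=\mu\e_q$ gives \eqref{eq:pendulum}. Moreover $\e_q=(1+o(1))2\w\Sigma/\Phi$ with $\Sigma>0$. Finally $\widetilde\Psi$ has constant Jacobian, and on a bounded set it is inverted by a single branch of $\Psi^{-1}$.
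\end{proof}

\section{Existence of small saddle and elliptic cycles (Theorem \ref{main:B})}
Take $\mu=0$. The zeros $(k/2,0)$ of $(p,\sin2\pi t)$ are nondegenerate. By \eqref{eq:pendulum}, for $k=-1,0,1$ the map $F_0$ has a unique fixed point $(t_k,p_k)$ in a fixed small neighborhood of $(k/2,0)$, and it lies at distance $O(e^{-cq})$ from that point. Write $DF_0=I+hM$ there. Since $\det DF_0=1$,
\begin{equation}\label{eq:trace}
\tr DF_0=2-h^2\det M=2+(-1)^k2\pi h^2(1+o(1)).
\end{equation}
The points $z_k=\widetilde\Psi(t_k,p_k)$ are fixed by $G^q$. Their orbits under $G$ follow $Z$, so their orbits under $H$ lie in $\{0<\|(x,y)\|<C/q\}$.

We now show that the traces are real. The antiholomorphic involution
$$\sigma(x,y)=(-\bar x-\bar y^2,-\bar y)$$
satisfies $\sigma G\sigma=G^{-1}$. As the $c_k$ are real, we have $\overline{u(t)}=-u(-\bar t)$ and $\overline{v(t)}=-v(-\bar t)$. Hence
$$\sigma(Z(t))=Z(-\bar t)+O^*(\eta).$$
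Now $z_k=Z(t_k)+O(e^{-cq}h)$ and $\eta=O(e^{-cq}h)$. So the coordinates $(t,p)$ of $\sigma(z_k)$ tend to $(-k/2,0)$. This point is fixed by $G^q$, and uniqueness gives $\sigma(z_k)=z_{-k}$. The same argument, based on $G(Z(t))=Z(t+1)+O^*(\eta)$, gives $G(z_{-1})=z_1$.

Thus $\sigma$ preserves the $G$-orbits of $z_0$ and of $z_1$. On each of them, $\tr DG^q$ is the complex conjugate of $\tr DG^{-q}$. These two traces are equal because the determinant is $1$, so they are real.

By \eqref{eq:trace}, the two real numbers $\tr DG^q-2$ have modulus $\asymp q^4\rho^q$, and their ratio tends to $-1$. One trace is therefore larger than $2$, which gives a saddle. The other lies in $(-2,2)$, which gives an elliptic cycle. \qed

\section{Existence of Herman rings in the dissipative case (Theorem \ref{main:C})}

\subsection{A periodic orbit of zero action}
Consider the Weierstrass vector fields
$$X_g(x,y)=(y,\ 6x^2-g/2).$$

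\begin{lemma}\label{lem:weier}
For some $g_0\ne0$, the family $X_g$ satisfies \eqref{eq:orbits} near $g_0$ with $A=0$. The coefficients of $e^{2\pi i\th}$ and of $e^{-2\pi i\th}$ in the first component of $Z_{g_0}$ are nonzero.
\end{lemma}
\begin{proof}
Let $\wp$ be the Weierstrass function of $\Z+\tau\Z$ and let $\zeta=e^{i\pi\tau}$. For real $\th$ one has the classical expansion
$$\wp(\th+\tau/2)=\mathrm{cst}-8\pi^2\sum_{k\ge1}\frac{k\zeta^k}{1-\zeta^{2k}}\cos2\pi k\th .$$
Hence the action of the loop $(\wp,\wp')(\th+\tau/2)$ is
$$\int_0^1\wp'(\th+\tau/2)^2d\th=128\pi^6\sum_{k\ge1}\frac{k^4\zeta^{2k}}{(1-\zeta^{2k})^2}.$$
This is a constant multiple of $E_4'(\tau)$, where
$$E_4(\tau)=1+240\sum_{k\ge1}\frac{k^3\zeta^{2k}}{1-\zeta^{2k}}=\frac{3}{4\pi^4}\,g_2(\tau).$$
It is known that $E_4$ has critical points \cite{SS}, and one of them is easy to locate. The function $E_4$ is real on $\Re\tau=1/2$. It vanishes at the two points $1+j$ and $1/(1-j)$ of this line, since both are equivalent to $j$ under $SL(2,\Z)$. At an extremum $\tau_0$ between them we have $E_4'(\tau_0)=0$ and $E_4(\tau_0)\ne0$.

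Take $\tau=\tau_0$, $g_0=g_2(\tau_0)$ and
$$\Omega(g)=(g/g_0)^{1/4},\qquad Z_g(\th)=\bigl(\Omega^2\wp,\ \Omega^3\wp'\bigr)(\th+\tau_0/2).$$
Then \eqref{eq:orbits} follows from $\wp''=6\wp^2-g_0/2$.
\end{proof}

\subsection{Applying the KAM theorem}
Let $\a\to0$ in $DC(\gamma,\kappa)$. The numbers $|h|/q\asymp q\rho^{q/2}$ tend to $0$ with bounded consecutive ratios. So we can choose $q\equiv3\pmod6$ with $|h|\asymp q\a$. Then $q\asymp\ln(1/\a)$, and $\d=\a/h$ has modulus $\asymp1/q$. In \eqref{eq:pendulum} we substitute
$$t=-\frac\varsigma4+\frac{3\varsigma}{\pi^2}\d^2x,\qquad p=\frac{3\varsigma}{\pi^2}\d^3y,\qquad\mu=\varsigma-\frac{3\varsigma}{2\pi^2}\d^4g .$$
Then $\sin2\pi t+\mu=\frac{3\varsigma}{\pi^2}\d^4\bigl(6x^2-g/2+O(\d^4)\bigr)$. In the coordinates $(x,y)$ the map $F_\mu$ becomes
$$\id+\a\bigl(X_g+O(q^{-4})\bigr),$$
uniformly for bounded $(x,y,g)$.

Since $\mu\to\varsigma$, we have $1-a=(1+o(1))|\e_q|$, and $|\e_q|\asymp|h|^2/q^2\asymp\a^2$. In particular $|a|<1$. The Jacobian $\l=a^{2q}$ satisfies $1-\l=(1+o(1))2q|\e_q|$, so $|1-\l|\le2(1-|\l|)$. By Lemma \ref{lem:weier}, case (2) of Theorem \ref{th:kam} applies with the parameter $g$. For every small $\a$ it gives a value of $g$, hence of $a$, and a Herman ring $\ph$ of $H_a$ with period $2q$ and rotation number $\a$. In the rescaled coordinates $\ph$ converges to $Z_{g_0}$.

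\subsection{Conclusion}
Choose a holomorphic $N$ near $\T$ with $\det(\ph',N)=1$. In the coordinates $(\th,r)\mapsto\ph(\th)+rN(\th)$, the map $H_a^{2q}$ reads $(\th+\a+O(r),\l r+O(r^2))$. As $|\l|<1$, the ring is attracting.

Suppose that $\ph$ extends to the unit disk as a function of $e^{2\pi i\th}$ or of $e^{-2\pi i\th}$. The circle $\ph(\T)$ lies within $O(q^{-2})$ of $Z(-\varsigma/4)$. By the maximum principle, so does the image of the disk. The rescaled coordinate $x$ is holomorphic on the ball of radius $c/q$ around that point. Hence one of the two Fourier coefficients of index $\pm1$ of $x\circ\ph$ vanishes. For small $\a$ this contradicts Lemma \ref{lem:weier}. So the ring is genuine. \qed

\section{Proof of the positivity proposition}\label{sec:fourier}
We prove Proposition \ref{prop:fourier}. All indices are prime to $3$.

\subsection{The equation}
We look for $c_k=c_k^0(1+\b_k)$, $|k|\le K$, with $\b$ real and $\b_{-k}=\b_k$. By symmetry it is enough to solve the equations with $0<k\le K$. For such $k$ put
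$$\xi_k=\frac{\pi k}q\le\frac{3\pi}5,\qquad\nu_k=\frac k{s_k}=\frac{\xi_k}{\sin\xi_k}\in[1,2],$$
$$B(\b,\b')_k=\sum_{\substack{l+m=k,\ l\equiv m\,(3)\\|l|,|m|\le K}}\pi_{l,m}\b_l\b'_m,\qquad\pi_{l,m}=\frac{c_l^0c_m^0}{kc_k^0}.$$
The equations become $1+\b=\nu B(1+\b,1+\b)$, that is
\begin{equation}\label{eq:beta}
\b-2\nu B(1,\b)=\nu B(1,1)-1+\nu B(\b,\b).
\end{equation}
The formula for $c_k^0$ gives
\begin{equation}\label{eq:weights}
\begin{aligned}
&0<\pi_{l,m}=\frac3k\bigl(1+O(\rho^{2\min(l,m)})\bigr)&&\text{if }l,m>0,\\
&|\pi_{-n,k+n}|\le C\rho^{2n}/k&&\text{if }n>0.
\end{aligned}
\end{equation}
Without the restriction $|l|,|m|\le K$, the $\pi_{l,m}$ add up to $1$ by Lemma \ref{lem:dixon}. So $B(1,1)_k=1+O(\rho^{2(K-k)}/k)$.

\subsection{Existence and upper bound}
For $L\ge10$ we use the norm
$$\|\b\|=\max_{0<k\le K}|\b_k|/W_k,\qquad W_k=\xi_k^{3/2}e^{L\xi_k}.$$
We assume that $L/q$ is small, so that $\rho^2e^{2\pi L/q}\le1/2$. The constants in (a), (b) and (c) do not depend on $L$ or $q$.

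\smallskip\noindent(a) \emph{We have $\|\nu B(1,1)-1\|\le C(L^{-1/2}+q^{-1})$.} Indeed $\nu_k-1\le C\xi_k^2$ and $\xi^{1/2}e^{-L\xi}\le L^{-1/2}$. The truncation contributes at most $C\rho^{2(K-k)}q^{3/2}k^{-5/2}\le C/q$.

\smallskip\noindent(b) \emph{We have $\|B(\b,\b')\|\le C\|\b\|\,\|\b'\|$.} This follows from \eqref{eq:weights}, because $W_lW_m\le CW_{l+m}$ for $l,m>0$, and
$$W_n\le Ce^{\pi Ln/q},\qquad W_n\le W_{k+n}\le(1+n)^{3/2}e^{\pi Ln/q}W_k .$$

\smallskip\noindent(c) \emph{If $L/q$ is small enough, then $\|\b\|\le C\|\b-2\nu B(1,\b)\|$.} The same inequalities and a comparison with a Riemann sum give
$$\frac{|2\nu_kB(1,\b)_k|}{W_k}\le\Bigl(2\nu_k\int_0^1x^{3/2}e^{-L\xi_k(1-x)}dx+\frac Ck\Bigr)\|\b\| .$$
The integral is at most $\min(2/5,1/(L\xi_k))$. Moreover $\nu_k\le1.05$ when $\xi_k\le1/2$. So the first term in the parenthesis is at most $0.84$, and the parenthesis is at most $0.9$ for $k$ larger than an absolute constant $k_1$.

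If (c) fails, there are sequences with $L/q\to0$, $\|\b\|=1$ and $\|\b-2\nu B(1,\b)\|\to0$. The maximum defining $\|\b\|$ is then attained at some $k\le k_1$. A subsequence of $(q/\pi)^{3/2}\b$ converges termwise to a nonzero even sequence $\b^*$ with $|\b^*_k|\le|k|^{3/2}$. By \eqref{eq:weights} we can pass to the limit in each equation, and we get
$$kc_k^0\b_k^*=2\sum_{l+m=k,\ l\equiv m\,(3)}c_l^0\,c_m^0\b_m^* .$$
The symmetric sequence $(c_k^0\b_k^*)$ thus defines a nonzero holomorphic solution of the linearized system on $\rho<|z|<1/\rho$. This contradicts Lemma \ref{lem:dixon}.

\smallskip
The space of sequences is finite dimensional, so by (c) the linear map on the left of \eqref{eq:beta} has a uniformly bounded inverse. Fix $L$ large, and then let $q$ be large. By (a), (b) and the contraction principle, \eqref{eq:beta} has a real solution with $\|\b\|\le1$. Thus
\begin{equation}\label{eq:upper}
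|\b_k|\le\xi_k^{3/2}e^{L\xi_k}.
\end{equation}
This gives the upper bound on $c_k/c_k^0$ and the convergence $c_k\to c_k^0$.

\subsection{Lower bound}
Let $y_k=1+\b_k=c_k/c_k^0$. By \eqref{eq:upper} there is $c>0$ such that $y_k\ge1/2$ for $0<k\le cq$. By \eqref{eq:weights} and \eqref{eq:upper},
$$y_k=\nu_k\sum_{\substack{l+m=k,\ l\equiv m\,(3)\\l,m>0}}\pi_{l,m}y_ly_m+O(1/k).$$
Suppose that $y_k\ge\d$ for $0<k\le J$, where $J\ge cq$ and $\d>0$ does not depend on $q$. We claim that, for $q$ large, $y_k\ge\d^2/4$ when $J<k\le\min(K,3J/2)$.

We argue by induction on $k$. All the terms of the sum are then positive. Those with $l,m\le J$ have total weight at least $(2J-k)/k-O(1/k)\ge1/3-O(1/q)$. Hence $y_k\ge\d^2/3-O(1/q)\ge\d^2/4$.

A number of applications of the claim that does not depend on $q$ covers all $k\le K$. This completes the proof of Proposition \ref{prop:fourier}. \qed

\begin{thebibliography}{LGJV}
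\bibitem[Ab]{Ab} M. Abate, The residual index and the dynamics of holomorphic maps tangent to the identity, Duke Math. J. 107 (2001).
\bibitem[BS]{BS} E. Bedford, J. Smillie, Polynomial diffeomorphisms of $\C^2$. II. Stable manifolds and recurrence, J. Amer. Math. Soc. 4 (1991).
\bibitem[Bu]{Bu} X. Buff, Hénon maps tangent to the identity, Section 5 of: J. Xénelkis de Hénon, Hénon maps: a list of open problems, Arnold Math. J. (2024), arXiv:2312.03907.
\bibitem[CCL]{CCL} R. Calleja, A. Celletti, R. de la Llave, A KAM theory for conformally symplectic systems: efficient algorithms and their validation, J. Differential Equations 255 (2013).
\bibitem[Cao]{Cao} J. Cao, Dynamics on projective K3 surfaces: Herman rings, arXiv:2609.38013.
\bibitem[Di]{Di} A. C. Dixon, On the doubly periodic functions arising out of the curve $x^3+y^3-3\alpha xy=1$, Quart. J. Pure Appl. Math. 24 (1890).
\bibitem[FM]{FM} S. Friedland, J. Milnor, Dynamical properties of plane polynomial automorphisms, Ergodic Theory Dynam. Systems 9 (1989).
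\bibitem[GS]{GS} V. Gelfreich, D. Sauzin, Borel summation and splitting of separatrices for the Hénon map, Ann. Inst. Fourier 51 (2001).
\bibitem[GY]{GY} N. Goncharuk, M. Yampolsky, Rotation domains for maps of bounded type, arXiv:2605.20376.
\bibitem[Ha]{Ha} M. Hakim, Analytic transformations of $(\C^p,0)$ tangent to the identity, Duke Math. J. 92 (1998).
\bibitem[Kr]{Kr} R. Krikorian, Existence of Exotic rotation domains and Herman rings for quadratic Hénon maps, arXiv:2511.01044.
\bibitem[LGJV]{LGJV} R. de la Llave, A. González, À. Jorba, J. Villanueva, KAM theory without action-angle variables, Nonlinearity 18 (2005).
\bibitem[Ma]{Ma} H. Masur, Closed trajectories for quadratic differentials with an application to billiards, Duke Math. J. 53 (1986).
\bibitem[Mo]{Mo} J. Moser, On invariant curves of area-preserving mappings of an annulus, Nachr. Akad. Wiss. Göttingen Math.-Phys. Kl. II (1962).
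\bibitem[SS]{SS} H. Saber, A. Sebbar, On the critical points of modular forms, J. Number Theory 132 (2012).
\bibitem[Va]{Va} A. N. Varchenko, Newton polyhedra and estimation of oscillating integrals, Funct. Anal. Appl. 10 (1976).
\bibitem[Ya]{Ya} M. Yampolsky, KAM-renormalization and Herman rings for 2D maps, arXiv:2106.04991.
\end{thebibliography}
\end{document}
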